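\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\Nc}{N_{\mathrm{crit}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathcal{Z}}

\title[Courant--Herrmann bounds]{Courant--Herrmann bounds for almost every analytic metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the number of nodal domains and critical points of linear combinations of Laplace eigenfunctions on closed manifolds of dimension $d\geq2$. For almost every real-analytic metric in any analytic conformal class, every non-constant combination of $M$ among the first $k$ eigenfunctions has $O\big(k(\log k)^{d-1}+k^{1/d}M^{d-1}\big)$ critical points, and at most as many nodal domains. The estimate holds for all coefficients at once, and every nodal domain is counted, however small. It has the order of Courant's bound, up to a logarithmic factor, when $M\leq k^{1/d}$, and it is polynomial in $k$ for all $M$. For general smooth metrics it is known that no bound exists, even when $M=2$.
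\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical background}\hfill
\medskip

On an interval, a linear combination of the first $k$ Sturm--Liouville eigenfunctions has at most $k-1$ interior zeroes. This is the upper half of the Sturm--Hurwitz theorem \cite{Stu,BH}.

\medskip

Band and Charron \cite{BC} found its counterpart for quantum graphs. On a generic graph with $\beta$ independent cycles and $|V_b|$ boundary vertices, a combination of $M$ among the first $k$ eigenfunctions has at most $k-1+\beta+(M-1)(|V_b|+2\beta-2)$ zeroes. Thus the bound for one eigenfunction persists, with a correction that grows with the number of terms.

\medskip

On a manifold, the $k$-th eigenfunction has at most $k$ nodal domains by Courant's theorem. The Courant--Herrmann conjecture asserted the same for all combinations of the first $k$ eigenfunctions, and it is false \cite{Vir,GZ,Arn}. In fact, Buhovsky, Logunov and Sodin \cite{BLS} and B\'erard, Charron and Helffer \cite{BCH} constructed smooth surfaces on which an eigenfunction minus a constant has infinitely many nodal domains.

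\medskip

Outside of special geometries such as the round sphere, the known positive results change the question or give no rate. One may discard the nodal domains on which the function stays below a threshold. This coarse count was introduced in \cite{PS}, and it obeys a Courant-type bound for all combinations \cite{BPP}, with a constant that blows up as the threshold goes to zero. One may instead take the coefficients at random and bound the average count \cite{Nic,GW}. For an analytic metric, subanalytic geometry shows that the count is bounded for each fixed $k$ (see \cite{Koi} for surfaces), but says nothing about the dependence on $k$.

\medskip

The situation is similar for critical points, even of a single eigenfunction. For generic metrics there are finitely many \cite{Uhl} (see \cite{ADLT} for other generic properties), and on orientable surfaces their number generically tends to infinity \cite{GY}. The analogy with B\'ezout's theorem suggests the upper bound $Ck$ \cite{Zel}. No upper bound holds for all smooth metrics, and it is asked in \cite{BLS} whether there is one for analytic metrics.

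\medskip

We show that, once a null set of analytic metrics is removed, the exact count satisfies a bound of the same shape as on graphs. The proof draws on several earlier ideas: complexification of eigenfunctions \cite{DF}, transversality with respect to the metric \cite{Uhl}, analytic WKB expansions \cite{Sjo}, and Yomdin's quantitative Sard theorem \cite{Yom,YC}. The scheme of excluding near-degeneracies by interpolation and the Borel--Cantelli lemma was used for periodic points in \cite{KH}.

\subsection{Definitions}\hfill
\medskip

\begin{itemize}
\item $(X,g_0)$ is a closed connected real-analytic Riemannian manifold of dimension $d\geq 2$. We fix a real orthonormal basis $e_1,e_2,\ldots$ of eigenfunctions of $-\Delta_{g_0}$, with eigenvalues $\nu_\alpha^2$.
\item We fix any $\ep,\rho>0$. Let $\omega=(\omega_\alpha)_{\alpha\geq1}$ be independent and uniformly distributed in $[-1,1]$, and set
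\[
\varphi_\omega=\ep\sum_{\alpha\geq1}\omega_\alpha e^{-\rho\nu_\alpha}e_\alpha\,,\qquad g=g_\omega=e^{2\varphi_\omega}g_0\,.
\]
Each $g_\omega$ is real-analytic. ``Almost every'' refers to the law of $\omega$.
\item $\Delta$, $\nabla$, inner products and integrals on $X$ are those of $g$, unless stated otherwise. The eigenvalues of $-\Delta$ are $0=\la_1<\la_2\leq\ldots$, with real orthonormal eigenfunctions $f_n$.
\item $N(F)$ is the number of connected components of $\{F\neq0\}$, and $\Nc(F)$ is the number of critical points of $F$.
\item We write $m=k^{1/d}$. The metrics $g_\omega$ are uniformly equivalent, so $\la_2\geq c$ and $\la_{k+1}\leq Cm^2$ for all $\omega$.
\item We embed $X$ analytically in a Euclidean space \cite{Gra}, with coordinates $x$. The points of its complexification at distance less than $r$ from $X$ form the tube $X_r$.
\item For $x_0\in X$, the orthogonal projection of $x-x_0$ to the tangent space at $x_0$ gives holomorphic coordinates $z=(z_1,\ldots,z_d)$. In these coordinates, $P(r)=\{\max_i|z_i|<r\}\subset\C^d$ and $G'=(\partial_1G,\ldots,\partial_dG)$.
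\end{itemize}

\section{Results}

Our main result is the following bound.

\begin{thm}\label{thm1}
There are $C,c>0$, depending only on $X,g_0,\ep,\rho$, such that for each $k\geq2$ the following holds with probability at least $1-C\exp(-ck^{1/d})$. For all $M\leq k$, every non-constant real linear combination $F$ of $M$ of the functions $f_1,\ldots,f_k$ satisfies
\begin{equation}\label{main}
N(F)\leq\Nc(F)\leq C\left(k(\log k)^{d-1}+k^{1/d}M^{d-1}\right).
\end{equation}
Consequently, for almost every $\omega$, \eqref{main} holds for all $k\geq2$, all $M$ and all such $F$, with a constant depending on $\omega$.
\end{thm}

\begin{remark}
The exceptional set of metrics does not depend on $F$, so the coefficients may be chosen in the worst possible way after the metric is known. Since $g_0$ and $\ep$ are arbitrary, the metrics which satisfy \eqref{main} are dense in the space of smooth metrics.
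\end{remark}

Three cases are worth stating separately. For almost every $\omega$:
\begin{itemize}
\item The eigenfunction $f_k$ has $O(k(\log k)^{d-1})$ critical points. This answers the question of \cite{BLS} outside a null set, with the order suggested by B\'ezout's theorem up to the logarithm. The same bound holds for $N(f_k-t)$, uniformly in $t\in\R$.
\item Every combination of at most $k^{1/d}\log k$ of the first $k$ eigenfunctions has $O(k(\log k)^{d-1})$ nodal domains.
\item Every combination of the first $k$ eigenfunctions has $O(k^{d-1+1/d})$ nodal domains. On a surface the bound is $O(k\log k+M\sqrt k)=O(k^{3/2})$.
\end{itemize}

\begin{remark}
We do not claim that the logarithm or the dependence on $M$ is optimal. For unrestricted combinations, there are always examples with $ck$ nodal domains \cite{BPP}, so the best exponent lies between $1$ and $d-1+1/d$. Some metrics must be excluded from \eqref{main}, since $\cos x_1$ has infinitely many critical points on a flat torus.
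\end{remark}

\section{Proof of Theorem \ref{thm1}}

Adding a constant to $F$ does not change its critical points. We may therefore assume that $F$ is \emph{normalized}, meaning that
\[
F=\sum_{n\in I}a_nf_n\,,\qquad I\subset\{2,\ldots,k\}\,,\qquad |I|=M\,,\qquad \sum_{n\in I}a_n^2=1\,.
\]
We also assume that $k$ is large. The constants $C,c>0$ may change from line to line, but never depend on $\omega,k,M,F$ or $x_0$.

\subsection{Strategy of the proof}\hfill
\medskip

Let $R$ be a large multiple of $m\log k+M$. We study the complex points at which $|F'|<e^{-CR}$. If this set has only small components, the critical points can be counted by an inequality of pluripotential theory. We do this in section \ref{sec:global}.

\medskip

A large component would contain many points, far more than $M$, at which $F$ is nearly critical and takes nearly the same value. In sections \ref{sec:response} to \ref{sec:indep} we show that the values of $F$ at such points respond independently to changes of $\omega$. The difficulty is that $F$ may vanish there to a high order.

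\medskip

In section \ref{sec:sard} we deduce that such a configuration is too unlikely to occur for any choice of the $M$ coefficients. Sections \ref{sec:growth} and \ref{sec:gaps} contain the preliminary estimates.

\subsection{Growth in the complex domain}\label{sec:growth}\hfill
\medskip

We use three standard facts.

\begin{itemize}
\item[(A)] For each small $r>0$ there is $r'>0$ with the following property. If $(\Delta+\la)v=w$ on $P(r)\cap\R^d$, where $0\leq\la\leq Cm^2$ and $w$ is holomorphic on $P(r)$, then $v$ extends holomorphically to $P(r')$ and
\[
\sup_{P(r')}|v|\leq e^{Cm}\Big(\|v\|_{L^2(P(r)\cap\R^d)}+\sup_{P(r)}|w|\Big).
\]
This is interior analytic regularity \cite{MN}, applied to $v(x)e^{s\sqrt\la}$.
\item[(B)] Fix a connected complex domain $U$, a compact set $U_0\subset U$ and a ball $B$ of real points of $U$. Let $\Lambda\geq1$ and let $G$ be holomorphic on $U$, with $|G|\leq e^{\Lambda}$ on $U$ and $|G|\geq e^{-\Lambda}$ at some point of $U_0$. Then $\|\log|G|\|_{L^1(U_0)}\leq C\Lambda$ and $\|G\|_{L^2(B)}\geq e^{-C\Lambda}$. These follow from the sub-mean value inequality and the two-constants theorem.
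\item[(C)] For each $\kappa>0$ we have $|e_\alpha|\leq Ce^{\kappa\nu_\alpha}$ on some tube. If $b$ is holomorphic and $|b|\leq1$ on a fixed tube, its coefficients in the basis $(e_\alpha)$ are at most $Ce^{-c\nu_\alpha}$. See \cite{See,Zel}.
\end{itemize}

By (C), the metrics $g_\omega$ are holomorphic and uniformly bounded on a fixed tube. This is why the constants in (A) are independent of $\omega$.

\begin{lemma}\label{lem:jets}
Let $G$ be a complex combination of eigenfunctions with eigenvalues at most $\la_{k+1}$, with $\|G\|_{L^2}=1$. Then $|G|\leq e^{Cm}$ on a fixed tube. At every point $p$ of a smaller fixed tube, some Taylor coefficient of $G$ of order at most $Cm$ has modulus at least $e^{-Cm}$.
\end{lemma}

\begin{proof}
The upper bound follows from (A). By (B), $|G|\geq e^{-Cm}$ at some point of any real ball of a small fixed radius. If the ball and $p$ are close enough, the Taylor series at $p$ converges geometrically on the ball. The terms of order greater than $C'm$ then contribute less than half of this lower bound, for $C'$ large. So one of the remaining terms is at least $e^{-C''m}$.
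\end{proof}

\subsection{Gaps between eigenvalues}\label{sec:gaps}\hfill
\medskip

For a function $b$, a superscript $b$ denotes the derivative at $y=0$ when $\varphi_\omega$ is replaced by $\varphi_\omega+yb$. We extend this to complex $b$ by linearity, and write $D_\alpha=\partial/\partial\omega_\alpha$. The conformal change formula gives
\[
-\Delta^b=S_b:=2b\Delta-(d-2)\nabla b\cdot\nabla\,.
\]
If $\la_n$ is simple, then
\begin{equation}\label{var}
(\Delta+\la_n)f_n^b=S_bf_n-\la_n^bf_n\,,\qquad \langle f_n^b,f_n\rangle=-\frac d2\int bf_n^2\,,
\end{equation}
and
\[
\la_n^b=\int b\,\mathcal L_{\la_n}(f_n^2)\,,\qquad \mathcal L_\la:=\frac{d-2}{2}\Delta-2\la\,.
\]
For a multiple eigenvalue $\la$, the one-sided derivatives are the eigenvalues of the quadratic form $f\mapsto\int b\,\mathcal L_\la(f^2)$ on the eigenspace.

\begin{lemma}\label{lem:gap}
There is $C_0$ such that the event
\[
\G_k=\{\la_{n+1}-\la_n\geq e^{-C_0m}\text{ for all }n\leq k\}
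\]
has probability at least $1-e^{-m}$.
\end{lemma}

\begin{proof}
Let $f,\tilde f$ be orthonormal eigenfunctions with eigenvalues $\la,\tilde\la\in[\la_2,\la_{k+1}]$. Put $w=(f-\tilde f)(f+\tilde f)$ and $W=\mathcal L_\la(f^2)-\mathcal L_{\tilde\la}(\tilde f^2)$. Applying the first estimate of (B) to both factors of $w$, we see that $|w|\geq e^{-Cm}$ somewhere in a fixed tube. The second estimate then gives $\|w\|_{L^2}\geq e^{-Cm}$.

Since $-\mathcal L_\la\geq2\la_2$, we get $|\int wW|\geq e^{-Cm}$ whenever $|\la-\tilde\la|\leq e^{-C'm}$, with $C'$ large. We expand $w$ in the basis $(e_\alpha)$ and use (C). This shows that
\begin{equation}\label{split}
\Big|\int e_\alpha W\Big|\geq e^{-Cm}\quad\text{for some $\alpha$ with }\nu_\alpha\leq Cm\,.
\end{equation}

The eigenvalues are Lipschitz in each $\omega_\alpha$, so almost surely all $D_\alpha\la_n$ exist. At such an $\omega$, the quadratic form above is scalar on each eigenspace for every $b=e_\alpha$, because the left and right derivatives list its eigenvalues in opposite orders. By \eqref{split}, the spectrum is then simple. If moreover $\gamma:=\la_{n+1}-\la_n\leq e^{-C'm}$, then $|D_\alpha\gamma|\geq\kappa:=e^{-Cm}$ for some $\alpha$ with $\nu_\alpha\leq Cm$.

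Now fix all coordinates except $\omega_\alpha$. The sum $\la_1+\dots+\la_n$ is the minimum, over $n$-dimensional subspaces, of the trace of the Dirichlet form relative to the $L^2$ form. For each subspace which is minimizing at some value of $\omega_\alpha$, the first two derivatives of this trace are at most $Ck^2$. So the sum is Lipschitz and semiconcave with constant $Ck^2$, and $D_\alpha\gamma$ has total variation at most $Ck^2$.

We can thus divide $[-1,1]$ into $Ck^2/\kappa$ intervals, inside each of which $D_\alpha\gamma$ varies by at most $\kappa/2$. The set where $\gamma\leq t$ and $|D_\alpha\gamma|\geq\kappa$ therefore has measure at most $Ck^2t/\kappa^2$. We take $t=e^{-C_0m}$ with $C_0$ large and sum over $\alpha$ and $n$.
\end{proof}

\begin{lemma}\label{lem:der}
Assume that $\la_{n+1}-\la_n\geq\frac12e^{-C_0m}$ for all $n\leq k$. If $b$ is holomorphic and $|b|\leq1$ on a fixed tube, then $|f_n^b|\leq e^{Cm}$ on a smaller fixed tube, for $n\leq k$. The same holds for the second derivatives of $f_n$ in two such directions.
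\end{lemma}

\begin{proof}
Equation \eqref{var} and the gap give $|\la_n^b|+\|f_n^b\|_{L^2}\leq e^{Cm}$, and we apply (A). For the second derivatives, we differentiate \eqref{var} and repeat the argument.
\end{proof}

\subsection{Response to an oscillating perturbation}\label{sec:response}\hfill
\medskip

We now compute $F^b=\sum a_nf_n^b$ when $b$ is a wave packet at $x_0$. Let
\[
b=e^{\psi/\tau}\,,\qquad \psi=\psi_\zeta=\ii\,\zeta\cdot z-\sum_l(x_l-x_{0,l})^2\,,
\]
where $\zeta\in\C^d$ and $\tau$ is small. The function $\psi$ is defined on the whole tube. Put
\[
Q=\nabla\psi\cdot\nabla\psi\,,\qquad T=2\nabla\psi\cdot\nabla+\Delta\psi\,.
\]
Fix a spherical shell in $\R^d\setminus\{0\}$ which contains the $g_\omega$-unit covectors at $x_0$ for all $\omega$. Let $\Z_s$ be its $s$-neighbourhood in $\C^d$. We choose $s_0,r_1>0$ so small that $|Q|\geq c$ for $\zeta\in\Z_{4s_0}$ and $z\in P(4r_1)$, and that the upper bound of Lemma \ref{lem:jets} holds on $P(4r_1)$.

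\medskip

We look for an operator $\mathcal Y=b\sum_{j\geq1}\tau^jY_j$ with $[\Delta,\mathcal Y]=S_b$. For then $(\Delta+\la_n)\mathcal Yf_n=S_bf_n$ for all $n$ simultaneously. Comparing powers of $\tau$ gives the recursion
\begin{equation}\label{rec}
QY_j+TY_{j-1}+[\Delta,Y_{j-2}]=
\begin{cases}-(d-2)\nabla\psi\cdot\nabla&j=1,\\ 2\Delta&j=2,\\ 0&j\geq3,\end{cases}
\end{equation}
with $Y_{-1}=Y_0=0$. The differential operator $Y_j$ has order at most $j$, annihilates constants and is holomorphic in $\zeta$.

\medskip

Expanding the commutators, $Y_j$ is a sum of at most $C^j$ products. Each product has at most $2j$ factors, of total order at most $j$, with bounded holomorphic coefficients. Cauchy's estimates on nested polydiscs give
\[
\sup_{P(3r_1)}|Y_jG|\leq(C_1j)^j\sup_{P(4r_1)}|G|\,.
\]
Given $R$, we set $J=\lfloor R/(2C_1)\rfloor$ and
\[
h(p;\zeta,\tau)=\sum_{j=1}^J\tau^jY_jF(p)\,.
\]
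For $|\tau|\leq1/R$ the $j$-th term is at most $2^{-j}e^{Cm}$. Hence $h$ is holomorphic and bounded by $e^{Cm}$ on $P(3r_1)\times\Z_{4s_0}\times\{|\tau|<1/R\}$.

\begin{prop}\label{prop:wkb}
There are $c_1,r_2>0$ such that the following holds when $R/m$ is large enough. If $\omega\in\G_k$, $\zeta\in\Z_{4s_0}$ is real and $\frac1{4R}\leq\tau\leq\frac1{2R}$, then
\[
\big|F^b(p)-b(p)\,h(p;\zeta,\tau)\big|\leq e^{-c_1R}\qquad\text{for }p\in P(r_2)\,.
\]
\end{prop}

\begin{proof}
Let $\chi$ be a cutoff on $X$, supported in $P(2r_1)$ and equal to $1$ on $P(r_1)\cap\R^d$. Put
\[
u_n=\chi\, b\sum_{j=1}^J\tau^jY_jf_n\,,\qquad w_n=(\Delta+\la_n)u_n-S_bf_n\,.
\]
Where $\chi=1$, \eqref{rec} gives
\[
w_n=b\left(\tau^{J-1}\big(TY_J+[\Delta,Y_{J-1}]\big)+\tau^J[\Delta,Y_J]\right)f_n\,.
\]
This is holomorphic on $P(r_1)$ and bounded by $|b|R^22^{-J}e^{Cm}$. We have $|b|\leq1$ on $X$, $|b|\leq e^{-cR}$ on the part of $X$ outside $P(r_1)$, and $|b|\leq e^{CrR}$ on $P(r)$. Therefore $|w_n|\leq e^{-cR}$ on $X$, and also on $P(r)$ for a small fixed $r$.

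The integrals $\langle u_n,f_n\rangle$ and $\int bf_n^2$ are also at most $e^{-cR}$. To see this, move the contour to $z+\ii t\chi_1(z)\zeta$, where $t>0$ is small and $\chi_1$ is a cutoff supported in $P(r_1)$ and equal to $1$ near $0$. On the new contour, $\operatorname{Re}\psi\leq-\frac t2\chi_1|\zeta|^2-|z|^2\leq-c$.

By \eqref{var}, the difference $v_n=f_n^b-u_n$ satisfies
\[
(\Delta+\la_n)v_n=-w_n-\la_n^bf_n\,,\qquad|\langle v_n,f_n\rangle|\leq e^{-cR}\,.
\]
Pairing the equation with $f_n$ shows that $|\la_n^b|\leq e^{-cR}$. The gap gives $\|v_n\|_{L^2}\leq e^{Cm-cR}$, and (A) gives the same bound on a fixed polydisc $P(r_2)$. It remains to multiply by $a_n$ and sum.
\end{proof}

We now fix $r_0>0$, small enough for the following. Propositions and lemmas above apply on $P(5r_0)$, for all the tubes that we use, and $|\psi_\zeta|\leq c_1/16$ on $P(5r_0)$ for $\zeta\in\Z_{4s_0}$. One further smallness condition appears in the next proof.

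\subsection{The response does not vanish}\label{sec:nonzero}\hfill
\medskip

The first terms of $h$ vanish at a point where $F$ vanishes to a high order. The next lemma finds a later term which is not too small.

\begin{lemma}\label{lem:nonzero}
For every $p\in\overline{P(2r_0)}$ there are $r\leq Cm$ and $\zeta\in\Z_{s_0}$ such that
\[
|Y_rF(p)|\geq e^{-Cm\log k}\,.
\]
\end{lemma}

\begin{proof}
Assume first that $d\geq3$. We use the linear coordinates $w=g(p)^{1/2}(z-p)$, in which the metric at $p$ is the identity. Let $\Delta_0=\sum\partial_{w_i}^2$ and
\[
H_l(\xi)=(\xi\cdot\partial_w)^lF(p)\,,\qquad A_l=\max_{\xi\in\R^d,\,|\xi|=1}|H_l(\xi)|\,.
\]
A symmetric multilinear form on a Euclidean space attains its norm on the diagonal \cite{Ban}. So every partial derivative of $F$ of order $l$ at $p$ is at most $A_l$, and this remains true after a real rotation of the coordinates $w$.

Since $F$ has mean zero, $\|F-F(p)\|_{L^2}\geq1$. By Lemma \ref{lem:jets}, $A_l\geq e^{-Cm}$ for some $1\leq l\leq L$, where $L\leq Cm$. Put $\Theta=k^3$, and let $r$ maximize $A_l\Theta^{-l}$ over $1\leq l\leq L$. Then
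\begin{equation}\label{Ar}
A_r\geq\Theta^{-L}e^{-Cm}\geq e^{-Cm\log k}\,.
\end{equation}

Given a real unit vector $\xi$, choose $\zeta$ so that the differential of $\psi_\zeta$ at $p$ is $\ii\xi$ in the coordinates $w$. This $\zeta$ is within $Cr_0$ of a real unit covector at $x_0$, so $\zeta\in\Z_{s_0}$ if $r_0$ is small. We rotate so that $\xi\cdot\partial_w=\partial_1$. Freezing the principal coefficients of \eqref{rec} at $p$, where $Q=-1$, leads to the operators
\[
Z_1=\ii(d-2)\partial_1\,,\qquad Z_j=-2(2\ii\partial_1)^{j-2}\big(\Delta_0+(d-2)\partial_1^2\big)\quad(j\geq2)\,.
\]

To compare $Y_j$ with $Z_j$, we give an operator $Y=\sum c_\gamma\partial^\gamma$ of order at most $L$ the norms
\[
\|Y\|_j=\sum_\gamma\Theta^{|\gamma|}\sup\Big\{|c_\gamma(w)|:\max_i|w_i|\leq\frac1k\Big(1-\frac j{2L}\Big)\Big\}\,,\qquad j\leq L\,.
\]
On these polydiscs, the coefficients of $Q^{-1}$, $T$ and $\Delta$ are within $C/k$ of their values at $p$. A derivative which falls on a coefficient of $Y$ costs a factor $CLk$ instead of $\Theta$, and $CLk\leq\Theta/k$. In $Y\Delta$, the terms in which $i\geq1$ derivatives fall on a coefficient of $\Delta$ have relative size at most $(CL/\Theta)^i$. It follows that
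\[
\|(Q^{-1}T+2\ii\partial_1)Y\|_j\leq\frac Ck\Theta\|Y\|_{j-1}\,,\qquad\|[\Delta,Y]\|_j\leq\frac Ck\Theta^2\|Y\|_{j-2}\,,
\]
and $\|\partial_1Y\|_j\leq(1+C/k)\Theta\|Y\|_{j-1}$.

Let $\epsilon_j=(2\Theta)^{-j}\|Y_j-Z_j\|_j$. As $\|Z_j\|_j\leq C(2\Theta)^j$, the recursion \eqref{rec} gives
\[
\epsilon_j\leq\epsilon_{j-1}+\frac Ck\,(1+\epsilon_{j-1}+\epsilon_{j-2})\,.
\]
Since $L\leq k$, we get $\epsilon_j\leq Cj/k$. By the choice of $r$,
\begin{equation}\label{YZ}
|(Y_r-Z_r)F(p)|\leq\|Y_r-Z_r\|_r\,A_r\Theta^{-r}\leq C2^r\,\frac rk\,A_r\,.
\end{equation}

We now choose $\xi$. For $r\geq2$,
\[
|Z_rF(p)|=2^{r-1}\left|\frac{|\xi|^2\Delta_\xi H_r(\xi)}{r(r-1)}+(d-2)H_r(\xi)\right|.
\]
On homogeneous polynomials of degree $r$, the operator $|\xi|^2\Delta_\xi$ is diagonal in the decomposition into spherical harmonics, with non-negative eigenvalues. So the expression between the bars has $L^2$ norm on the sphere at least $\|H_r\|_{L^2}\geq cr^{-(d-1)/2}A_r$. Hence, for some $\xi$,
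\[
|Z_rF(p)|\geq c2^rr^{-(d-1)/2}A_r\,.
\]
This is also clear for $r=1$. Since $r^{(d+1)/2}\leq Ck^{3/4}$, it is more than twice the error \eqref{YZ}. With \eqref{Ar}, this proves the lemma for $d\geq3$.

If $d=2$, then $Y_1=0$ and $Y_{j+2}=\tilde Y_j\Delta$, where $\tilde Y_0=2/Q$ and the $\tilde Y_j$ with $j\geq1$ satisfy \eqref{rec} with zero right-hand side. Their frozen versions are $\tilde Z_j=-2(2\ii\partial_1)^j$. We repeat the argument with $\Delta F$ in place of $F$ and with $0\leq l\leq L$, using $\|\Delta F\|_{L^2}\geq\la_2$. This time $\max_\xi|\tilde Z_r\Delta F(p)|=2^{r+1}A_r$, and we get the required bound for $Y_{r+2}F(p)$.
\end{proof}

\subsection{Independent responses at many points}\label{sec:indep}\hfill
\medskip

From now on,
\[
K=4(M+2)\,,\qquad R=A(m\log k+K)\,,
\]
where $A$ is a large constant, fixed in the next proof. We call $p_1,\ldots,p_{2K}\in\overline{P(2r_0)}$ \emph{spaced} if, for some coordinate $z_\iota$,
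\[
|z_\iota(p_j)|=r_0\Big(1+\frac j{2K}\Big)\qquad\text{for all }j\,.
\]

\begin{prop}\label{prop:indep}
Let $\omega\in\G_k$, let $F$ be normalized and let $p_1,\ldots,p_{2K}$ be spaced. There is a set $\mathcal A$ of $K$ indices, all with $\nu_\alpha\leq CR$, such that
\begin{equation}\label{indep}
\max_j\Big|\sum_{\alpha\in\mathcal A}y_\alpha D_\alpha F(p_j)\Big|\geq e^{-CR}\max_{\alpha\in\mathcal A}|y_\alpha|\qquad\text{for all }y\in\R^{\mathcal A}\,.
\end{equation}
\end{prop}

\begin{proof}
Write $h_j(\zeta,\tau)=h(p_j;\zeta,\tau)$ and $u_j=e^{\ii z_\iota(p_j)}$, and let $\mathbf e$ be the $\iota$-th basis vector. We consider the matrix
\[
\mathcal M(\zeta,\tau)=\Big(u_j^n\,h_j(\zeta+n\tau\mathbf e,\tau)\Big)_{1\leq j\leq2K,\ 0\leq n<2K}\,.
\]
If $A$ is large, it is holomorphic on $\Z_{3s_0}\times\{|\tau|<1/R\}$, and $\|\mathcal M\|\leq e^{C(m+K)}$. We will bound its determinant from below at a complex point where $\tau$ is much smaller than $1/R$, and then propagate this bound to the range of Proposition \ref{prop:wkb}. In Steps 1 to 3, the constants do not depend on $A$, provided that $k$ is large.

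\medskip

\emph{Step 1: a point near which all $h_j$ vary slowly.}
Let $\tau_0=k^{-10}$. By Lemma \ref{lem:nonzero} and Cauchy's estimate in $\tau$, each $|h_j|$ is at least $e^{-Cm\log k}$ somewhere on $\Z_{s_0}\times\{|\tau|\leq\tau_0\}$. We apply the $L^1$ estimate of (B) in the variables $(\zeta,\tau/\tau_0)$ and sum over $j$. This gives a point $(\zeta_0,\tau)$ of the same set where
\[
\prod_j|h_j|\geq e^{-\Lambda}\,,\qquad\Lambda=CKm\log k\leq k^2\,.
\]

By Jensen's formula, $s\mapsto\prod_jh_j(\zeta_0+s\mathbf e,\tau)$ has at most $C\Lambda$ zeroes in $|s|\leq s_0/2$. So some circle centred at $0$, of radius at most $s_0/4$, is at distance at least $c/\Lambda$ from all zeroes. By the maximum principle, the product is at least $e^{-\Lambda}$ at a point of this circle. We call the corresponding vector $\zeta$.

At $\zeta$, each $|h_j|$ is at least $e^{-C\Lambda}$. Also, $\log|h_j(\zeta+s\mathbf e,\tau)|$ is harmonic and at most $\Lambda$ for $|s|<c/\Lambda$. By Harnack's inequality,
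\begin{equation}\label{slow}
|h_j(\zeta+s\mathbf e,\tau)|\leq2|h_j(\zeta,\tau)|\qquad\text{for }|s|\leq c/\Lambda^2\,.
\end{equation}

\emph{Step 2: the determinant at this point.}
Let $\mathsf d_j$ be the forward difference of step $\tau\mathbf e$, acting on the factor $h_j$ only. Vandermonde's identity for the commuting operators $u_j(1+\mathsf d_j)$ gives
\[
\det\mathcal M=\prod_{j<l}\big(u_l-u_j+u_l\mathsf d_l-u_j\mathsf d_j\big)\prod_jh_j\,.
\]
By \eqref{slow} and Cauchy's estimates, $|\mathsf d_j^{\,i}h_j|\leq(CK\Lambda^2\tau_0)^i|h_j|$ at $\zeta$, for $i<2K$. Moreover $|u_l-u_j|\geq c(l-j)/K$, so $V:=\prod_{j<l}(u_l-u_j)$ satisfies $|V|\geq e^{-CK^2}$. Expanding the product,
\[
\left|\frac{\det\mathcal M}{V\prod_jh_j}-1\right|\leq\big(1+CK^2\Lambda^2\tau_0\big)^{2K^2}-1\leq\frac12\,.
\]
Hence $|\det\mathcal M(\zeta,\tau)|\geq e^{-CKR/A}$.

\medskip

\emph{Step 3: return to real parameters.}
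We have $|\det\mathcal M|\leq e^{CKR/A}$ everywhere. By (B) in the variables $(\zeta,R\tau)$, there are a real $\zeta\in\Z_{s_0}$ and $\tau\in[\frac1{4R},\frac1{2R}]$ with $|\det\mathcal M(\zeta,\tau)|\geq e^{-CKR/A}$. Let $\sigma_K$ denote the $K$-th largest singular value. Since $|\det\mathcal M|\leq\|\mathcal M\|^{K-1}\sigma_K(\mathcal M)^{K+1}$, we get
\[
\sigma_K(\mathcal M)\geq e^{-CR/A}\,.
\]

Let $b_n=\exp(\psi_{\zeta+n\tau\mathbf e}/\tau)=e^{\psi_\zeta/\tau}e^{\ii nz_\iota}$. By Proposition \ref{prop:wkb},
\[
F^{b_n}(p_j)=e^{\psi_\zeta(p_j)/\tau}\mathcal M_{jn}+O(e^{-c_1R})\,,
\]
and $|e^{\psi_\zeta(p_j)/\tau}|\geq e^{-c_1R/4}$ by the choice of $r_0$. We fix $A$ so large that the matrix $(F^{b_n}(p_j))$ has $\sigma_K\geq e^{-c_1R/2}$.

\medskip

\emph{Step 4: choice of the coordinates.}
Each $b_n$ is bounded by $e^{CR}$ on a fixed tube. By (C) and Lemma \ref{lem:der}, truncating its expansion in $(e_\alpha)$ at $\nu_\alpha\leq C'R$ changes $F^{b_n}(p_j)$ by at most $e^{-c_1R}$, if $C'$ is large. Since $F^{e_\alpha}=\ep^{-1}e^{\rho\nu_\alpha}D_\alpha F$, the matrix $(D_\alpha F(p_j))_{j,\ \nu_\alpha\leq C'R}$ has $\sigma_K\geq e^{-CR}$.

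Project its columns onto the span of its first $K$ left singular vectors, and choose $K$ columns whose projections have maximal determinant in modulus. By Cramer's rule, every other projected column is a combination of these with coefficients of modulus at most $1$. There are at most $CR^d$ columns, so the smallest singular value of the chosen ones is still at least $e^{-CR}$. This proves \eqref{indep}.
\end{proof}

\subsection{Many nearly critical points on one level}\label{sec:sard}\hfill
\medskip

We will use Yomdin's quantitative Sard theorem \cite{Yom,YC}. It states that for a real polynomial of degree $L$ on a ball of radius $\eta$ in $\R^n$, the values at the points where the gradient is at most $\gamma$ can be covered by $C(n,L)$ intervals of length $\eta\gamma$.

\begin{lemma}\label{lem:sard}
Fix an integer $L$. Let $G$ be holomorphic on $P(4r_0)$ with $|G|\leq B$, let $\mathcal C\subset P(3r_0)$ be a cube of small side $\eta$, and let $\gamma\geq B\eta^L$. Then $\{G(z):z\in\mathcal C,\ |G'(z)|\leq\gamma\}$ can be covered by $C_L$ discs of radius $C_L\eta\gamma$.
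\end{lemma}

\begin{proof}
Replacing $G$ by its Taylor polynomial of degree $L$ changes $G'$ by $O(\gamma)$ and $G$ by $O(\eta\gamma)$ on $\mathcal C$. We apply Yomdin's theorem to the real and imaginary parts of this polynomial.
\end{proof}

Fix an integer $E$ of size $e^{CR}$, with $C$ large, such that the constant in \eqref{indep} is at least $1/E$. Set
\[
\eta=E^{-6}\,,\qquad\delta=\eta^{8d+8}\,.
\]

\begin{prop}\label{prop:bad}
Fix $M$ and $x_0$. The following event has probability at most $e^{-m}$: $\omega\in\G_k$, and there are a normalized $F$ with $M$ terms, a number $t\in\C$ and spaced points $p_1,\ldots,p_{2K}$ such that
\begin{equation}\label{bad}
|F(p_j)-t|\leq\delta\quad\text{and}\quad|F'(p_j)|\leq\delta\qquad\text{for all }j\,.
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{prop:indep}, on this event \eqref{indep} holds for some $\mathcal A$. There are at most $k^M(CR)^{dK}\leq E^K$ pairs $(I,\mathcal A)$. For a fixed pair, the set of $\omega\in\G_k$ for which \eqref{indep} and \eqref{bad} hold for some choice of $a=(a_n)$, $t$ and $(p_j)$ is closed. It is enough to show that it has probability at most $\eta^K$.

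We fix the coordinates of $\omega$ outside $\mathcal A$ and call the others $y\in[-1,1]^K$. We use the maximum norm for $\theta=(y,a,t)\in\R^{K+M+2}$, and we call $(\theta,p_1,\ldots,p_{2K})$ \emph{bad} if all the conditions above hold.

Divide $[-1,1]^K$ into cubes of side $\eta$, and consider one which meets $\G_k$. On this cube the gaps are at least $\frac12e^{-C_0m}$, so we can choose the $f_n$, $n\in I$, smoothly in $y$. By Lemmas \ref{lem:jets} and \ref{lem:der}, if $E$ is large enough, the function
\[
G_\theta(z)=\sum_{n\in I}a_nf_n(y;z)-t
\]
is bounded by $2E$ for $z\in P(4r_0)$, $|a_n|\leq1$ and $|t|\leq E$. Its first and second differentials in $(\theta,z)$ have norm at most $E$.

We also divide the ranges of $a$, $t$ and each $p_j$ into cubes of side $\eta$. Over our cube of $y$, this gives at most $\eta^{-(4d+1)K}$ cells. Take a cell containing a bad point $(\theta^0,p_1^0,\ldots,p_{2K}^0)$, and let $\ell_j$ be the differential of $\theta\mapsto G_\theta(p_j^0)$ at $\theta^0$. For $\theta,\theta^*$ in the cell and $z$ in the cube of $p_j$,
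\begin{equation}\label{lin}
\begin{split}
|G_\theta(z)-G_{\theta^*}(z)-\ell_j(\theta-\theta^*)|&\leq CE\eta\,|\theta-\theta^*|\,,\\
|G_\theta'(z)-G_{\theta^*}'(z)|&\leq E\,|\theta-\theta^*|\,.
\end{split}
\end{equation}
Call $\theta$ bad if it belongs to a bad point of this cell.

\medskip

\emph{Claim.} Let $\eta^{8d+7}\leq s\leq\eta$. When a cube of side $s$ in the $\theta$-range of the cell is divided into cubes of side $\eta^{1/2}s$, at most $C^K\eta^{-K/4}$ of them contain a bad $\theta$.

\medskip

Let $\theta^*$ be the centre of the cube, and let $\theta$ be bad, with points $p_j$. By \eqref{bad} and \eqref{lin}, $|G_{\theta^*}'(p_j)|\leq2Es$. By Lemma \ref{lem:sard} with $L=8d+7$, the number $G_{\theta^*}(p_j)$ lies in one of $C$ discs of radius $CE\eta s$, which do not depend on $\theta$. Since $|G_\theta(p_j)|\leq\delta\leq\eta s$, the same is true of $\ell_j(\theta-\theta^*)$, by \eqref{lin}.

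Choose one disc for each $j$, and a cube of side $\eta s$ for $(a,t)$. There are at most $C^K\eta^{-(M+2)}=C^K\eta^{-K/4}$ choices. For two bad values of $\theta$ with the same choices, the $y$-components differ by at most $CE^2\eta s\leq\eta^{1/2}s$, by \eqref{indep} at $\theta^0$. So each choice accounts for at most $C^K$ of the smaller cubes, which proves the claim.

\medskip

We apply the claim $n=16d+12$ times, starting from $s=\eta$. Each subdivision multiplies the $y$-volume of a cube by $\eta^{K/2}$. Summing over the cells, the bad values of $y$ occupy a fraction at most
\[
\eta^{-(4d+1)K}\big(C\eta^{1/4}\big)^{nK}=\big(C^n\eta^2\big)^K\leq\eta^K
\]
of our cube. Fubini's theorem completes the proof.
\end{proof}

\subsection{Global bounds}\label{sec:global}\hfill
\medskip

\begin{proof}[Proof of Theorem \ref{thm1}]
Cover $X$ by finitely many polydiscs $P(r_0)$. By Lemma \ref{lem:gap} and Proposition \ref{prop:bad}, outside an event of probability $Cke^{-m}$ we have $\omega\in\G_k$, and \eqref{bad} does not occur for any $M$ in any of these charts. We fix such an $\omega$, a normalized $F$ and a chart. Put $\delta_0=\delta^3$ and
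\[
U=\{z\in P(2r_0):|F'(z)|<\delta_0\}\,.
\]

\emph{Every component $\Omega$ of $U$ which meets $P(r_0)$ is relatively compact in $P(2r_0)$.}
Otherwise, some $|z_\iota|$ takes all values in $[r_0,2r_0]$ on the connected set $\overline\Omega$. So $\overline\Omega$ contains $2K$ spaced points. Cover $\overline\Omega$ by $C\eta_0^{-2d}$ cubes of side $\eta_0=(\delta_0/E)^{1/(4d)}$, and apply Lemma \ref{lem:sard} with $L=4d$ to each. The connected set $F(\overline\Omega)$ is then covered by discs whose radii add up to at most
\[
C\eta_0^{1-2d}\delta_0\leq C(E\delta_0)^{1/2}\,.
\]
Its diameter is therefore at most $\delta$. Thus \eqref{bad} holds, which we have excluded.

\medskip

We now count the zeroes of $F'$ in these components. By Lemma \ref{lem:jets} applied to $F-F(x_0)$, one of the partial derivatives of $F$, say $\partial_1F$, is at least $e^{-Cm}$ somewhere in $P(r_0)$. By (B) and the Poincar\'e--Lelong formula, the hypersurface $\Sigma=\{\partial_1F=0\}$ has volume at most $Cm$ in $P(3r_0)$. Put
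\[
\Phi=(\partial_2F,\ldots,\partial_dF)\,,\qquad v=\log\big(|\Phi|^2+\delta_0^2\big)\,.
\]
The function $v$ is smooth and plurisubharmonic, and $|v|\leq CR$ on $P(4r_0)$.

For each component $\Omega$ as above, $F'$ is a proper holomorphic map from $\Omega$ to the ball of radius $\delta_0$ in $\C^d$. So $\Phi$ makes $\Sigma\cap\Omega$ a finite branched covering of the ball of radius $\delta_0$ in $\C^{d-1}$. The number of zeroes of $F'$ in $\Omega$ is at most the number $\mu(\Omega)$ of sheets. The form $(\ii\partial\bar\partial\log(|\xi|^2+\delta_0^2))^{d-1}$ has mass $c_d>0$ on that ball, independently of $\delta_0$. Hence
\[
c_d\sum_\Omega\mu(\Omega)\leq\int_{\Sigma\cap P(2r_0)}(\ii\partial\bar\partial v)^{d-1}\leq C\sup_{P(3r_0)}|v|^{d-1}\operatorname{vol}\big(\Sigma\cap P(3r_0)\big)\leq CmR^{d-1}\,.
\]
The middle step is the Chern--Levine--Nirenberg inequality \cite[Chapter III, \S3]{Dem}.

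Every critical point of $F$ in $P(r_0)$ lies in one of the components $\Omega$. Summing over the charts,
\[
\Nc(F)\leq Cm\,(m\log k+M)^{d-1}\leq C\left(k(\log k)^{d-1}+k^{1/d}M^{d-1}\right).
\]
This bound also holds after adding a constant to $F$. Each nodal domain contains a maximum point of $|F|$, so $N(F)\leq\Nc(F)$. This proves \eqref{main} for large $k$, and for small $k$ the probability bound is vacuous if $C$ is large.

\medskip

Finally, by the Borel--Cantelli lemma, for almost every $\omega$ the bound \eqref{main} holds for all $k\geq k_0(\omega)$. A combination of the first $k<k_0$ eigenfunctions is also a combination of the first $k_0$. So \eqref{main} holds for all $k\geq2$ with a constant depending on $\omega$.
\end{proof}

\end{document}
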